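\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\ }

\title{Long cycles emerge with the giant component\\ in sparse percolation on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Ajtai, Koml\'os and Szemer\'edi, a cycle of linear length appears in $G(n,p)$ at the same threshold as the giant component. We prove that this holds for sparse percolation on every finite vertex-transitive graph. If $G$ has degree $d$, $p=O(1/d)$, and $G_p$ has a giant component with probability bounded away from zero, then $G_{(1+\epsilon)p}$ has a cycle of linear length with probability arbitrarily close to one. No assumption is made on the degree, diameter, girth or expansion of $G$. The proof rests on a deterministic theorem which derives a linear cycle from a constant amount of connectivity between small connected sets. Transitivity can be replaced by the assumption that the host is regular and that the giant has no bottleneck of bounded size.
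\end{abstract}

\section{Introduction}

Erd\H os and R\'enyi \cite{ER} discovered that $G(n,p)$ acquires a component of linear size when $p$ passes $1/n$. Ajtai, Koml\'os and Szemer\'edi \cite{AKS81} proved that it acquires a cycle of linear length at the same point. Krivelevich and Sudakov \cite{KS} explained both facts by a short analysis of depth first search. Their argument also applies to the random subgraph $G_p$ of a host graph $G$, obtained by keeping each edge independently with probability $p$. For a $d$-regular host and $p=(1+\epsilon)/d$ it gives a path of length $\Omega(d)$, and a path of linear length if the host is pseudo-random.

Is it a general law that long cycles emerge together with the giant? Without expansion this has been hard to establish even for particular hosts. The giant in the hypercube $Q^d$ was found in 1982 \cite{AKS82}. A cycle of length $\Omega(2^d/(d\log d))$ was obtained in \cite{DEKK}, a nearly spanning cycle for large $pd$ in \cite{ADEKKL}, and a linear cycle for $p=(1+\epsilon)/d$ only very recently by Anastos \cite{An}, using subcubes and expansion estimates for the 2-core. The giant itself, in contrast, now has a theory valid for all finite vertex-transitive graphs \cite{Ea,EH}. For such graphs with no edges deleted, a linear cycle was recently found by Ma and Zhao \cite{MZ}, building on work of Segal and Verstra\"ete \cite{SV}. Their proof uses a polynomial isoperimetric inequality when there is one, and the algebraic structure of the graph otherwise. Neither is available for a random subgraph in general.

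In this paper we prove the law for all vertex-transitive hosts in the sparse regime (Theorem \ref{trans}):

\begin{quote}
{\em Let $G$ be vertex-transitive of degree $d$, and let $p\le C/d$. If $G_p$ has a component of size $\alpha n$ with probability at least $\alpha$, then $G_{(1+\epsilon)p}$ has a cycle of length $\beta n$ with probability at least $1-\delta$, where $\beta=\beta(\alpha,\epsilon,C,\delta)>0$.}
\end{quote}

For hosts of bounded degree this covers all values of $p$. It includes the torus $\mathbb{Z}_{\log n}\times\mathbb{Z}_{n/\log n}$, where sets of linear size have logarithmic boundary. It also includes products $K_m\,\square\,F$ with $F$ of bounded degree, where the giant consists of many large parts joined by a few random edges. The proof does not require knowing where the threshold is. Symmetry is used only to exclude bottlenecks of bounded size, and Theorem \ref{regular} treats every regular host without them.

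For a vertex set $X$ we write $\partial X$ for the set of edges leaving $X$. A vertex set is {\em connected} if it induces a connected graph. A {\em separation} is a pair $(A,B)$ of vertex sets covering the graph with no edge between $A\setminus B$ and $B\setminus A$; its {\em order} is $|A\cap B|$. Throughout, $\Delta\ge 3$ and $n$ is sufficiently large. We make no attempt to optimize constants.

\section{Main result}

The argument has a deterministic half and a probabilistic half. In the first we find disjoint grid minors covering a constant fraction of a well connected graph, join them by disjoint paths into an Eulerian structure, and use the grids to turn an Euler tour into a cycle. In the second we find such a well connected graph inside $G_{(1+\epsilon)p}$.

We quote four known results.

\begin{itemize}
\item[(A)] (Hind and Oellermann \cite{HO}; see also \cite{CS}.) Let $T$ be a set of {\em terminals} in a multigraph. Suppose that no two terminals can be separated by deleting fewer than $\ell$ edges and non-terminals. If an edge joins two non-terminals, then deleting it or contracting it preserves this property.

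\item[(B)] (Aharoni and Berger \cite{AB}, combined with the standard bound on the connectivity of independence complexes, see \cite{Me}.) Consider a matroid on $E$ and a graph on $E$ of maximum degree at most $D$, where $D\ge1$. If $|E\setminus F|\ge 2D(\mathrm{rk}\,E-\mathrm{rk}\,F)$ for every flat $F$, then some base of the matroid is an independent set of the graph.

\item[(C)] (Marx, Seymour and Wollan \cite{MSW}.) For every $k$ there is $\theta_0>k$ with the following property. Let $W$ be a set of more than $3t$ vertices of a graph, and call a set {\em small} if it contains fewer than $t$ vertices of $W$. Suppose that every separation of order less than $\theta_0$ has a small side (so these sides form a tangle). Let $Z$ be a set of $k$ vertices contained in no small side of a separation of order less than $k$. Then the graph has a $k\times k$ grid minor in which each branch set of the first column contains a vertex of $Z$.

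\item[(D)] (Bourgain \cite{Fr}; see \cite[Section 10.5]{OD}.) For every $L$ there is $\tau>0$ with the following property. Let $\omega$ contain each element $e$ of a finite set independently with probability $p_e$. Let $\cA$ be an event with $\Pr[\cA]\in[\frac14,\frac34]$ and $\sum_e p_e\Pr[e\text{ is pivotal for }\cA]\le L$. Then with probability at least $\tau$ there is a set $T$ of size at most $1/\tau$ such that conditioning on the value of $\omega\cap T$ changes the probability of $\cA$ by at least $\tau$.
\end{itemize}

A {\em $T$-path} joins two distinct terminals and has no terminal in its interior. A {\em connector} is a family of $T$-paths which, viewed as edges, form a connected graph on $T$. Edge-disjoint Steiner trees and connectors were packed by Lau \cite{La} and by West and Wu \cite{WW}. Requiring disjointness at the non-terminals costs a factor $\log|T|$ in general, already for Steiner trees \cite{CS}. Our first lemma removes this factor when the degrees are bounded.

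\begin{lemma}\label{conn}
Let $J$ be a multigraph with a set $T$ of at least two terminals, in which every non-terminal has degree at most $\Delta$. Suppose that any two terminals are joined by $2r\Delta^9$ edge-disjoint paths. Then $J$ has $r$ connectors such that no two of their paths share an edge or a non-terminal.
\end{lemma}

\begin{proof}
Put $\ell=2r\Delta^8$. The hypothesis of (A) holds. Apply (A) until no two non-terminals are adjacent, and then undo the contractions. We get a subgraph in which the non-terminals induce a forest and the terminals are $\ell$-edge-connected. Keeping this connectivity, delete edges for as long as possible. Then discard isolated non-terminals and suppress those of degree two. Now every non-terminal has degree at least three. Fix a terminal $t_0$, and call $X$ {\em tight} if $t_0\notin X$, $X\cap T\neq\emptyset$ and $|\partial X|=\ell$. By minimality, every edge leaves a tight set.

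\step{A hierarchy of cuts.} Let $\cL$ be a maximal laminar family of tight sets. Every edge leaves a member of $\cL$, by the usual uncrossing argument (cf.\ \cite{Ja}). Indeed, suppose that $e$ does not. Choose a tight $X$ with $e\in\partial X$ crossing as few members of $\cL$ as possible, and let it cross $Y\in\cL$. If $X\cap Y$ contains a terminal, then $X\cap Y$ and $X\cup Y$ are tight. Otherwise $X\setminus Y$ and $Y\setminus X$ are tight. Since $e\notin\partial Y$, it leaves one of the two new sets. Each of them crosses fewer members of $\cL$ than $X$ does, a contradiction.

Add to $\cL$ the whole vertex set and the singletons of all terminals. The {\em children} of $X\in\cL$ are the maximal members properly contained in $X$. For a non-terminal $v$ let $X_v$ be the smallest member containing $v$, and direct away from $v$ all edges at $v$ that lie inside $X_v$. Each such edge ends in a child of $X_v$, so no edge is directed twice. At least half of the edges at $v$ are directed away from $v$, since otherwise $|\partial(X_v\setminus\{v\})|<\ell$. An edge that is still undirected joins two children of some $X\in\cL$. Subdivide it by a new non-terminal, add this vertex to $X$ and to all members containing $X$, and direct both new edges away from it.

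Now all edges are directed and every non-terminal has out-degree at least two. The non-terminals still induce a forest, and no directed edge goes out of a member of $\cL$.

\step{Choosing the connections.} A {\em candidate} consists of a non-terminal $v$, called its {\em centre}, two edges from $v$ to different children of $X_v$, and a label $j\in[r]$. We view it as an edge of a multigraph $Q_{X_v,j}$ whose vertices are the children of $X_v$.

Partition the children of some $X$ into $a\ge2$ classes. Call a vertex $v$ with $X_v=X$ {\em crossing} if it sends edges to at least two classes. Add every other $v$ with $X_v=X$ to the one class it sends edges to. Each of the $a$ resulting sets is left by at least $\ell$ edges. Every such edge either leaves $X$ or starts at a crossing vertex, and it is counted only once. As $|\partial X|\le\ell$, there are at least $(a-1)\ell/\Delta=2r\Delta^7(a-1)$ crossing vertices.

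Say that two candidates conflict if their centres are at distance at most four in the forest of non-terminals. A candidate conflicts with at most $r\Delta^7$ others. By the last paragraph, (B) applies to the direct sum of the cycle matroids of all the $Q_{X,j}$. It gives a spanning tree of each $Q_{X,j}$ such that all the chosen centres are at distance at least five from each other. Let $I$ be the set of these centres.

\step{Routing.} Give each edge entering a terminal its own new endpoint, called a {\em sink}, and delete the terminals. We get a directed forest $F$. The heads of the two edges of a chosen candidate are its {\em sources}. We claim that $F-I$ has disjoint directed paths from all the sources to sinks.

If not, then by Menger's theorem some set $C$, smaller than the set of sources, meets all such paths. Let $R$ be the set of vertices reachable in $F-I-C$ from the sources outside $C$. It contains no sink. Let $\sigma$ be the number of sources in $R$, and let $C'$ be the set of non-sources in $C$. Then $|C'|<\sigma$.

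Let $R'$ be a component of the forest induced by $R$. It is a tree whose vertices have out-degree at least two in $F$, so at least $|R'|+1$ edges are directed out of it. Their heads are distinct and lie in $I\cup C$. Call a vertex {\em special} if it is a source in $R'$, or if it is one of these heads and is a centre or a source. Since $F$ has no cycle, a centre and its two sources include at most one special vertex. If they include one, then the centre is within distance two of $R'$. No vertex is within distance two of two centres, so there are at most $|R'|$ special vertices. Hence the number of edges from $R'$ to $C'$ exceeds the number of sources in $R'$.

Contract each of the, say, $c$ components of $R$. We obtain a forest with $c+|C'|$ vertices and at least $c+\sigma$ edges, which is impossible. This proves the claim.

Each chosen candidate therefore extends to a $T$-path between the two children it joins, and these paths are disjoint as required. By induction up the family $\cL$, the paths with label $j$ connect all terminals of every $X\in\cL$.
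\end{proof}

A {\em $k$-mesh} is a graph of minimum degree at least two which consists of disjoint trees $U_v$, one for each vertex $v$ of the $k\times k$ grid, and of exactly one edge between $U_u$ and $U_v$ for each edge $uv$ of the grid. A system of {\em legs} for it consists of $k$ disjoint paths, where the $i$-th path starts in $U_{(i,1)}$ and has no other vertex in the mesh. The next lemma finds a mesh in one graph with legs in a larger graph.

\begin{lemma}\label{mesh}
For every $k\ge2$ there is $\theta>k$ such that the following holds for all $t\ge k$. Let $F\subseteq F'$ be graphs, let $W\subseteq V(F)$ have size $4t$, and let $Z\subseteq V(F')$ have size $k$. Suppose that
\begin{enumerate}
\item every separation of $F$ of order less than $\theta$ has a side with fewer than $t$ vertices of $W$;
\item $F'$ has no separation $(A,B)$ of order less than $k$ with $Z\subseteq A$ and $|A\cap W|<t$.
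\end{enumerate}
Then $F$ contains a $k$-mesh which has legs in $F'$ ending in $Z$.
\end{lemma}

\begin{proof}
Put $\theta=\theta_0+k$. Delete edges of $F'$ outside $F$ for as long as Property 2 is kept. Call a separation $(A,B)$ of $F'$ {\em light} if $Z\subseteq A$ and $|A\cap W|<t$. By Property 1, a separation of order less than $\theta$ with $Z\subseteq A$ and $|A\cap W|\le 3t$ is light. In particular $(Z,V(F'))$ is light and has order $k$.

Let $(A,B)$ and $(A',B')$ be light of order $k$. Then $(A\cap A',B\cup B')$ is light, and so has order at least $k$. By submodularity $(A\cup A',B\cap B')$ has order at most $k$, so it too is light of order $k$. Hence there is a light separation $(A^*,B^*)$ of order $k$ such that $B^*\subseteq B$ for every light $(A,B)$ of order $k$. Put $Z^*=A^*\cap B^*$.

Let $xy$ be an edge of $F'$ outside $F$. By minimality, $F'-xy$ has a separation $(A,B)$ violating Property 2, say with $x\notin B$ and $y\notin A$. Then $(A\cup\{y\},B)$ is light of order $k$, so $x\notin B^*$. Thus all edges of $F'[B^*]$ belong to $F$.

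We apply (C) to $F'[B^*]$, $W\cap B^*$ and $Z^*$. If $(C,D)$ is a separation of $F'[B^*]$ of order less than $\theta_0$, then $(C\cup A^*,D\cup Z^*)$ is a separation of $F'$ of order less than $\theta$. So $C$ or $D$ is small. If the order is less than $k$, $C$ is small and $Z^*\subseteq C$, then $(C\cup A^*,D)$ violates Property 2. So $F'[B^*]$ has a grid minor whose first column is rooted at $Z^*$.

By Menger's theorem and Property 2, $F'[A^*]$ has $k$ disjoint paths from $Z^*$ to $Z$. Choose a spanning tree of each branch set and one edge for each edge of the grid, and delete leaves repeatedly to get a mesh. Extend the $k$ paths along the deleted parts of the trees to get its legs.
\end{proof}

A mesh can splice any collection of paths attached to it into one cycle, while contributing a constant fraction of its own vertices.

\begin{lemma}\label{splice}
Let $k=2h+10$ and let $M$ be a $k$-mesh. There is a set $I$ of $h$ rows with the following property. Choose any vertices $x_i\in U_{(i,1)}$, $i\in I$, and add any matching $\mu$ of new edges on some of them. Then $M+\mu$ has a cycle which contains $\mu$ and has at least $|V(M)|/(5k^2)$ vertices.
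\end{lemma}

\begin{proof}
Let $U_v$ be a largest tree. By symmetry assume that $v$ lies in the first $h+5$ rows. Let $Q$ be the subgrid with rows $h+7,\dots,2h+8$ and columns $1,\dots,h+2$. Let $a$ and $b$ be its corners in the first column, and let $I$ consist of the rows strictly between them.

The rest of the grid is 2-connected and contains $v$ and its neighbours. Take the corresponding part of $M$, together with its two edges to $U_a$ and $U_b$. Join the free ends of these two edges by an auxiliary edge, and delete leaves repeatedly. The result is 2-connected, and it contains $U_v$ with all edges of $M$ leaving $U_v$. These form a tree with at most four leaves. This tree has a path of length at least $|U_v|/5$ whose inner vertices have degree two. Take a cycle through this path and the auxiliary edge. It gives a path $L$ from $U_a$ to $U_b$, of length at least $|V(M)|/(5k^2)$, whose interior avoids the trees of $Q$.

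View $\mu$ as a matching on the first column of $Q$, and add the pair $ab$ to it. There is a non-crossing matching $\pi$ on the same points which forms a single cycle with it. Indeed, as long as there are at least two pairs, some two consecutive points belong to different pairs. Match these two points in $\pi$, remove them, and merge their pairs. Finally match the last two points.

Join each pair $i<j$ of $\pi$ along row $i$, column $j-i+1$ and row $j$. These paths lie in $Q$ and are disjoint. They lift to disjoint paths in $M$, which form the required cycle together with $L$ and $\mu$.
\end{proof}

We can now prove the deterministic theorem. It is essential for us that $K$ does not depend on $\gamma$.

\begin{thm}\label{det}
For every $\Delta$ there is $K=K(\Delta)$ such that for every $\gamma>0$ there is $\beta>0$ with the following property. Let $H$ be a graph on $n$ vertices with maximum degree at most $\Delta$. Suppose that $H$ has $\gamma n$ disjoint connected sets, any two of which are joined by $K$ edge-disjoint paths. Then $H$ has a cycle of length at least $\beta n$.
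\end{thm}

\begin{proof}
Put $h=12\Delta^9$ and $k=2h+10$, take $\theta$ from Lemma \ref{mesh}, and set
\[
s=4\Delta\theta,\qquad D=(\Delta+1)s,\qquad q=\frac{1}{5000kD^2},\qquad r=\frac kq,\qquad K=2r\Delta^9 .
\]
Call the given sets of size at most $2/\gamma$ {\em seeds}. Their number is $m_0\ge\gamma n/2$. We will first set aside a thin subgraph $N$ which keeps some of the seeds highly connected, and then pack meshes outside $N$.

\step{Step 1: pieces.} Run breadth first search from all seeds at once. This partitions their component into {\em cells}, one for each seed, so that every vertex is joined inside its cell to a nearest seed by a shortest path. For some $r_0\le\Delta/(q\gamma)$, the set $V_0$ of vertices within distance $r_0$ of the seeds satisfies $|\partial V_0|\le qm_0$.

For a vertex set $B$, let $\lambda(B)$ be the minimum of $|\partial X|$ over all $X\supseteq B$ that are disjoint from some seed. If such an $X$ has $|\partial X|<K$, then it contains no seed, and so it meets at most $|\partial X|$ seeds. It follows that $\lambda(\bigcup B_i)\le\sum\lambda(B_i)$ whenever the sum is less than $K$. A single vertex has $\lambda\le\Delta$, and a set containing a seed has $\lambda\ge K$.

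For each cell, take a rooted spanning tree of its intersection with $V_0$. Repeatedly cut off a lowest subtree with $\lambda\ge s$, and add what remains at the end to the last subtree removed. This partitions $V_0$ into connected {\em pieces} $B_1,\dots,B_m$, where $m\ge m_0$ and $s\le\lambda(B_j)\le D$. Each piece has at most $b=(2/\gamma)\Delta^{r_0+1}$ vertices.

Choose sets $X_j\supseteq B_j$ attaining $\lambda(B_j)$. We have $|\partial(X\setminus Y)|+|\partial(Y\setminus X)|\le|\partial X|+|\partial Y|$ for all $X,Y$. So if two of the $X_j$ intersect, we can remove the intersection from one of them and keep both boundaries of size at most $D$. Repeating this, we obtain disjoint sets $X_1,\dots,X_m$ covering $V_0$. Each has $|\partial X_j|\le D$ and contains no seed.

\step{Step 2: the subgraph $N$.} Independently give each seed the colour $i$ with probability $q$, for $1\le i\le k+1$, and otherwise leave it uncoloured. (The use of several classes of terminals follows an idea of Chuzhoy and Khanna \cite{CK}.) For each $i$, contract the seeds of colour $i$ to terminals and take $r$ connectors from Lemma \ref{conn}. Choose $k$ of them at random. Let $N_i\subseteq H$ consist of these $k$ connectors and the subgraphs induced by the seeds of colour $i$. If there is at most one such seed, no connectors are needed. Put $N=\bigcup N_i$.

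A given edge lies in $N_i$ with probability at most $2q$. A non-empty $N_i$ is connected and contains a seed, so it can meet $X_j$ only by using an edge of $\partial X_j$. Therefore
\begin{equation}\label{hit}
\Pr[N\text{ meets }X_j]\le 4kqD .
\end{equation}

Call a piece $B$ {\em good} if the following holds for every colour and every set $S$ of at most $k$ vertices outside $B$: each vertex of $B$ is joined to a seed of that colour by a path of length at most $\rho$ avoiding $S$. Put $\xi=q/(b\Delta)$. We claim that for a suitable $\rho=\rho(\Delta,\gamma)$, the expected number of pieces that are not good is at most $\xi m$.

Choose $\nu$ so that among $\nu$ given seeds every colour appears at least $s$ times with probability at least $1-\xi/(2s)$. Take integers $1=\rho_1<\rho_2<\dots<\rho_\nu$. Call a piece {\em atypical} if for some $j<\nu$ it is within distance $\rho_j$ of a cell with at least $\rho_{j+1}/\nu$ vertices. There are at most $\nu n/\rho_{j+1}$ such cells, and the piece is within distance $2\rho_j+r_0$ of the seed of one of them. So if the $\rho_j$ grow fast enough, at most $\xi m/2$ pieces are atypical.

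Let $B$ be any other piece. Since $\lambda(B)\ge s$, we can fix $s$ edge-disjoint paths from $B$ to a seed at distance more than $\rho_\nu$. By induction on $j$, the first $\rho_j$ vertices of each path meet at least $j$ cells. So with probability at least $1-\xi/2$, the first $\rho_\nu$ vertices of each path meet $s$ cells of every colour. Suppose this happens, and fix a colour. Assign distinct cells of this colour to the $s$ paths. Follow each path to its cell, and continue inside the cell to the seed. No edge lies on more than two of these walks, so $S$ meets at most $2\Delta k<s$ of them. This proves the claim with $\rho=2\rho_\nu+r_0+b$.

Obtain $V_1$ from $V_0$ by removing all sets $X_j$ that meet $N$ and all pieces that are not good. Then $V_1$ is disjoint from $N$. By (\ref{hit}), the expectation of $|\partial V_1|$ is at most $(2q+4kqD^2)m$, and the expected number of pieces disjoint from $V_1$ is at most $(4kqD+q)m$. Any other piece not contained in $V_1$ spans an edge of $\partial V_1$. Hence $|\partial V_1|$ plus the number of pieces not contained in $V_1$ has expectation at most $17kqD^2m<m/256$. Fix an outcome in which this sum is at most $m/256$.

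\step{Step 3: packing meshes.} A {\em gadget} is a $k$-mesh in $H[V_1]$ with a system of legs in $H$ ending in seeds of $k$ different colours. Consider families of gadgets whose meshes are disjoint and whose legs meet these meshes only in their first vertices. Legs of different gadgets may intersect. Choose such a family with the total number $w$ of vertices in the meshes as large as possible. Subject to this, let the total length of the legs be as small as possible. We show that $w$ is linear in $n$.

Let $x\in V_1$ lie on a leg. We claim that $x$ is within distance $\rho$ of a mesh, or of one of the last $\rho+1$ vertices of a leg of the same gadget. Suppose not. As $x$ is in a good piece, there is a path $P$ of length at most $\rho$ from $x$ to a seed of the one colour that this gadget does not use. It avoids all meshes. Let $y$ be its last vertex on a leg of the gadget. Replacing the part of that leg after $y$ by the part of $P$ after $y$ makes the leg shorter, a contradiction.

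Obtain $V_2$ from $V_1$ by removing all legs and all vertices within distance $\rho$ of a mesh. By the claim, $|V_1\setminus V_2|\le C_1w$ for some $C_1=C_1(\Delta,\gamma)$. Assume for a contradiction that $\Delta C_1w\le m/256$. Then $|\partial V_2|\le m/128$, and $V_2$ contains at least $m/2$ pieces. Mark one vertex in each of these pieces.

Start with the single part $V_2$. Whenever a part can be split into two sets, each with at least $s$ marks and with at most $\Delta\theta=s/4$ edges between them, split it. Suppose that each of the $a$ final parts has fewer than $8s$ marks. Then $a>m/(16s)$, and the boundaries of the parts have total size at most $m/128+as/2<as$. So some part $Y$ has $|\partial Y|<s$. As $Y$ has at least $s$ marks, it contains a piece $B$. It meets fewer than $9s$ pieces, so it is disjoint from some seed. This contradicts $\lambda(B)\ge s$.

Thus some final part $Y$ contains a set $W$ of $8s$ marks. We apply Lemma \ref{mesh} with $t=2s$ and $F=H[Y]$. To form $F'$, delete all meshes from $H$ and add a set $Z$ of new vertices $z_1,\dots,z_k$, joining $z_i$ to all vertices in seeds of colour $i$.

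If $(A,B)$ is a separation of $F$ of order less than $\theta$, then at most $\Delta\theta$ edges join $A$ to $B\setminus A$. One of these two sets has fewer than $s$ marks, and Property 1 follows. Now suppose that $(A,B)$ violates Property 2. Some mark of $W\setminus A$ has its piece disjoint from $A\cap B$, and hence from $A$. Also some $z_i$ lies outside $B$. The piece is good and is at distance more than $\rho$ from all meshes. So $F'$ has a path from it to $z_i$ avoiding $A\cap B$, which is impossible.

Lemma \ref{mesh} now gives a gadget that can be added to our family, a contradiction. Hence $w>m/(256\Delta C_1)$.

\step{Step 4: the cycle.} In each gadget keep only the $h$ legs in the rows given by Lemma \ref{splice}. Select gadgets in which these legs reach the same set of $h$ colours, and whose meshes have at least $w/2^{k+1}$ vertices in total. If only one gadget is selected, apply Lemma \ref{splice} with $\mu=\emptyset$. Otherwise delete all meshes from $H$, and replace each selected mesh by a terminal incident with the first edges of its $h$ legs.

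Remove fewer than $h/3$ edges from this graph, and consider two terminals. For some colour $i$, both of their legs of colour $i$ are intact, and so are all seeds of colour $i$. One of the $k$ connectors in $N_i$ is also intact. Since $N_i$ avoids the meshes, the two terminals are still connected. As $h/3=4\Delta^9$, Lemma \ref{conn} gives two disjoint connectors on the terminals. Being connected, the second has a subgraph with the same vertices of odd degree as the first. The union of this subgraph with the first connector has an Euler tour.

In $H$, this tour is a family of disjoint paths which becomes one cycle when their ends are suitably paired by auxiliary edges at each selected mesh. Treat the meshes one at a time. When the auxiliary edges at a mesh are removed, the rest of the cycle defines a matching $\mu$ on their ends. Lemma \ref{splice} then restores a single cycle. At the end we have a cycle of $H$ of length at least $w/(5k^22^{k+1})$.
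\end{proof}

We turn to the probabilistic half. The first lemma bounds the degrees at a small cost in density. It compares two models one vertex at a time, in the manner of Kuulasmaa \cite{Ku}.

\begin{lemma}\label{trunc}
For all $0<\eta<1$ and $C>0$ there is $\Delta$ with the following property. If $G$ has maximum degree $d$ and $p\le C/d$, then one can define a subgraph $G_p^*\subseteq G_p$ of maximum degree at most $\Delta$ such that
\[
\Pr[G_p^*\text{ contains a member of }\cF]\ \ge\ \Pr[G_{(1-\eta)^2p}\text{ contains a member of }\cF]
\]
for every family $\cF$ of subgraphs of $G$ of maximum degree at most three.
\end{lemma}

\begin{proof}
Put $\Delta=2\lceil(C+3)\eta^{-C-3}\rceil$. To {\em cap} a set is to replace it by $\emptyset$ if it has more than $\Delta/2$ elements. To {\em thin} a set is to delete each element independently with probability $\eta$.

Let $\xi$ be a random set with independent elements and expected size at most $C$. Let $\cA$ be an increasing family generated by sets of size at most three. Then $\xi$ is at least as likely to be in $\cA$ after capping as after thinning. To see this, assume that $\emptyset\notin\cA$, order the generators, and condition on the first one contained in $\xi$. The other elements are then conditioned on a decreasing event. So $\mathbb{E}[\,|\xi|\mid\xi\in\cA]\le C+3$ by Harris's inequality. Given $\xi\in\cA$, capping takes us out of $\cA$ with probability at most $2(C+3)/\Delta\le\eta^{C+3}$. By Jensen's inequality, thinning deletes all of $\xi$ with probability at least $\eta^{C+3}$.

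Orient $G$ arbitrarily. Obtain $H$ from $G_p$ by capping the set of outgoing edges at every vertex. Obtain $G_p^*$ from $H$ by capping the set of incoming edges at every vertex.

Condition on the states in $H$ of all edges not entering a vertex $y$. The edges entering $y$ have distinct tails, so they are still independent. Capping raises only the probability of the empty set, so each of them is present with probability at most $p$. Hence, one vertex at a time, we may replace the second capping by thinning without increasing the probability of containing a member of $\cF$. Then we fix the random choices of this thinning and do the same for the first capping. The result is $G_{(1-\eta)^2p}$.
\end{proof}

Hatami \cite{Ha} showed that an increasing event with a coarse threshold can be made almost certain by adding a bounded set. We need such sets to occur in a random sprinkling, and we get this by iterating (D). Given numbers $p_e$, let $\omega_t$ contain each element $e$ independently with probability $tp_e$.

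\begin{lemma}\label{boost}
For all $0<\eta,\delta<1/4$ there is $s$ such that for every $0<\zeta\le1$ there is $c>0$ with the following property. Suppose that $(1+\eta)p_e\le1-\delta$ for all $e$, and that $\cA$ is increasing with $\Pr[\omega_1\in\cA]\ge\delta$. Then with probability at least $c$, the set $\omega_\zeta$ contains a member of
\[
\{T:\ |T|\le s,\ \Pr[\omega_{1+\eta}\cup T\in\cA]\ge1-\delta\}.
\]
\end{lemma}

\begin{proof}
Consider any increasing event, and let $\mu(t)$ be its probability under $\omega_t$. Suppose that $1\le t\le1+\eta$, $\mu(t)\in[\delta,1-\delta]$ and $\mu'(t)\le1/\eta$. We claim that for some $\tau=\tau(\eta,\delta)>0$:
\begin{quote}
$(*)$ with probability at least $\tau$, the set $\omega_t$ contains a set of size at most $1/\tau$ whose addition to a fresh copy of $\omega_t$ raises the probability of the event by at least $\tau$.
\end{quote}
A union or an intersection of at most $1/\delta$ independent copies of the event has probability in $[\frac14,\frac34]$, and (D) applies to it by Russo's formula. So the conclusion of (D) holds for a single copy, with some $\sigma=\sigma(\eta,\delta)$ in place of $\tau$. If all the changes it provides are increases, we keep only the elements that are present and obtain $(*)$.

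Otherwise, conditioning some set of at most $1/\sigma$ elements to be absent lowers the probability by at least $\sigma$. Drop from this set the elements with $tp_e<\sigma^2/2$. The decrease is still at least $\sigma/2$. The remaining elements are all absent with probability at least $\delta^{1/\sigma}$, so adding them all raises the probability by at least $\delta^{1/\sigma}\sigma/2$. They are all present with probability at least $(\sigma^2/2)^{1/\sigma}$. So $(*)$ holds in this case too.

Now start with $t=1$ and $T=\emptyset$, and consider the probability that $\omega_t\cup T\in\cA$. Stop when it reaches $1-\delta$. While its derivative in $t$ exceeds $1/\eta$, increase $t$. Otherwise apply $(*)$, look for one of the sets it provides in a fresh copy of $\omega_{\zeta\tau}$, and add this set to $T$. Each search succeeds with probability at least $\tau(\zeta\tau/2)^{1/\tau}$.

The probability under consideration never decreases. So $t$ stays below $1+\eta$, and there are at most $1/\tau$ searches. The union of the fresh copies can be coupled to lie inside $\omega_\zeta$. This proves the lemma with $s=\tau^{-2}$.
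\end{proof}

We are now in a position to prove our main results. The first uses no symmetry.

\begin{thm}\label{regular}
For all $0<\alpha,\epsilon<1$ and $C>0$ there is $s$ such that for all $R\ge1$ and $\delta>0$ there is $\beta>0$ with the following property. Let $G$ be a $d$-regular graph on $n$ vertices, and let $p\le C/d$ and $(1+\epsilon)p\le1$. Suppose that for every set $S$ of at most $s$ vertices, all but at most $R$ vertices $y$ of $G$ satisfy
\[
\Pr[\,y\text{ lies in a component of }G_p-S\text{ with at least }\alpha n\text{ vertices}\,]\ge\alpha .
\]
Then $G_{(1+\epsilon)p}$ has a cycle of length at least $\beta n$ with probability at least $1-\delta$.
\end{thm}

\begin{proof}
Put $\eta=\epsilon/100$, so that $(1+12\eta)p\le1-\eta$. Take $\Delta$ from Lemma \ref{trunc} for $\eta$ and $2C$. Let $K=2K(\Delta)$, with $K(\Delta)$ as in Theorem \ref{det}. Put
\[
\delta_1=\min\{\alpha^2/2,\ \eta^{K(\Delta+1)}/(2K)\},
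\]
take $s_1$ from Lemma \ref{boost} for $\eta$ and $\delta_1$, and let $s=2Ks_1$. Below, $c_1,c_2,\dots$ are positive constants depending only on $\alpha,\epsilon,C,R$.

Obtain $G^+$ from $G$ by adding a vertex $g$ adjacent to all others. Let $\omega_t$ contain each edge of $G$ with probability $tp$ and each edge at $g$ with probability $t/n$.

\step{Step 1: many disjoint paths.} Fix a set $P$ of $R+1$ vertices of $G$. We claim that with probability at least $c_1$, the graph $\omega_{1+6\eta}$ has $K$ paths from $P$ to $g$ that are disjoint apart from $g$.

By the hypothesis, if $|S|\le s$ then $\omega_1-S$ has a path from $P$ to $g$ with probability at least $\alpha(1-e^{-\alpha})\ge\delta_1$. Apply Lemma \ref{boost} to this event $K$ times, using independent copies of $\omega_{\eta/K}$. Each time we work in $G^+-S$, where $S$ is the set of vertices of $G$ covered by the edge sets found so far. With probability at least a positive constant we find edge sets $T_1,\dots,T_K$, no two of which cover a common vertex of $G$, such that
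\[
\Pr[\,\omega_{1+\eta}\cup T_i\text{ has a path from }P\text{ to }g\,]\ge1-\delta_1\qquad(1\le i\le K).
\]

Put $t_0=(1+\eta)(1-\eta)^{-3}\le1+5\eta$. Take an independent copy of $\omega_{t_0}$, and let $H$ consist of its subgraph $G^*_{t_0p}$ and its edges at $g$. Obtain $H'$ by deleting each edge of $H$ independently with probability $\eta$. Apply Lemma \ref{trunc} conditionally on the edges at $g$ and on the random choices for the deletion. It shows that $H'\cup T_i$ has a path from $P$ to $g$ with probability at least $1-\delta_1$.

Suppose that some set $Z$ of fewer than $K$ vertices of $G$, none covered by $T_i$, meets all paths from $P$ to $g$ in $H\cup T_i$. With conditional probability at least $\eta^{K(\Delta+1)}$ all edges of $H$ at $Z$ are deleted, and then $H'\cup T_i$ has no such path. So such a set $Z$ exists with probability at most $1/(2K)$.

Hence with probability at least $1/2$ it exists for no $i$. Every set of fewer than $K$ vertices of $G$ misses some $T_i$, so none of them separates $P$ from $g$ in $H\cup T_1\cup\dots\cup T_K$. Menger's theorem gives the claim.

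\step{Step 2: a subgraph of bounded degree.} We have $pd\ge1/2$, since otherwise the component of each vertex has expected size at most two. All but $R$ vertices $u$ lie in components of $G$ with at least $\alpha n$ vertices. For each such $u$, the graph $G_{\eta p}$ has a path on $R+1$ vertices starting at $u$ with probability at least $c_2$. Indeed, if $d\ge2R$ we grow the path greedily, with at least $d/2$ unexposed edges available at each step. If $d<2R$, then $p\ge1/(4R)$ and we use any fixed path of $G$.

Let $W$ be the set of neighbours of $g$ in $\omega_{1+7\eta}$. Call $u$ {\em attached} in a subgraph of $G$ if this subgraph has a path $P$ on $R+1$ vertices starting at $u$, and $K$ disjoint paths from $P$ to $W$. By Step 1, each $u$ as above is attached in $\omega_{1+7\eta}$ with probability at least $c_1c_2$. Given $W$, this event is witnessed by subgraphs of maximum degree three. By Lemma \ref{trunc}, $u$ is attached in $G^*_{(1+10\eta)p}$ with probability at least $c_1c_2$.

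Since $\mathbb{E}|W|\le2$, with probability at least $c_3$ there are $c_3n$ attached vertices and $|W|\le1/c_3$. As the degrees are bounded, we can then choose $c_4n$ of the paths $P$ to be disjoint. So $G_{(1+10\eta)p}$ has the following increasing property with probability at least $c_3$: some subgraph of maximum degree at most $\Delta$ has a set $W$ of at most $1/c_3$ vertices and $c_4n$ disjoint connected sets, each joined to $W$ by $K$ disjoint paths.

By Lemma \ref{boost} there is an edge set $T$, of size bounded in terms of $\alpha,\epsilon,C,R,\delta$, such that $G_{(1+\epsilon)p}\cup T$ has this property with probability at least $1-\delta$. When it does, delete the edges of $T$, add their ends to $W$, and discard the connected sets meeting $W$. We get a spanning subgraph $H\subseteq G_{(1+\epsilon)p}$ of maximum degree at most $\Delta$, a set $W$ of bounded size, and $c_4n/2$ disjoint connected sets, each joined to $W$ by $K$ disjoint paths in $H$.

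\step{Step 3: applying Theorem \ref{det}.} Define the {\em type} of such a connected set $B$ to be
\[
\{X\cap W:\ X\supseteq B,\ |\partial X|<K/2\},
\]
with boundaries taken in $H$. Two sets $B,B'$ of the same type are joined by $K/2$ edge-disjoint paths. Otherwise there is $X\supseteq B$ disjoint from $B'$ with $|\partial X|<K/2$. There is then $X'\supseteq B'$ with $|\partial X'|<K/2$ and $X'\cap W=X\cap W$. The set $X'\setminus X$ contains $B'$, misses $W$ and is left by fewer than $K$ edges, which is impossible.

The number of types is bounded, so Theorem \ref{det} applies to the sets of the most frequent type.
\end{proof}

\begin{thm}\label{trans}
For all $0<\alpha,\epsilon,\delta<1$ and $C>0$ there are $\beta>0$ and $n_0$ with the following property. Let $G$ be a vertex-transitive graph of degree $d$ on $n\ge n_0$ vertices, and let $p\le C/d$ and $(1+\epsilon)p\le1$. Suppose that $G_p$ has a component with at least $\alpha n$ vertices with probability at least $\alpha$. Then $G_{(1+\epsilon)p}$ has a cycle of length at least $\beta n$ with probability at least $1-\delta$.
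\end{thm}

\begin{proof}
Let $\cA_y$ be the event that the component of $y$ has at least $\alpha n$ vertices. Its probability $\mu(\cdot)$, as a function of the edge density, does not depend on $y$, and $\mu(p)\ge\alpha^2$. Choose $p_1\in[p,(1+\epsilon/3)p]$ with $\mu'(p_1)\le3/(\epsilon p)$, and work in $G_{p_1}$. Put
\[
I(x,y)=p_1\sum_{e\ni x}\Pr[e\text{ is pivotal for }\cA_y].
\]
By Russo's formula, $\sum_xI(x,y)=2p_1\mu'(p_1)\le8/\epsilon$ for every $y$. By transitivity $\sum_yI(x,y)$ does not depend on $x$, so it is also at most $8/\epsilon$.

Let $|S|\le s$. Let $\cA_y^S$ be the event that $\cA_y$ holds after all edges at $S$ are deleted, and let $f$ be the probability of $\cA_y$ given the edges not at $S$. Since $p_1\le1-\epsilon/3$ and $p_1d\le2C$, we have $(1-p_1)^d\ge q$ for some $q=q(\epsilon,C)>0$. So $1-f\ge q^s$ whenever $\cA_y^S$ fails. The Efron--Stein inequality for the edges at $S$ now gives
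\[
\Pr[\cA_y\setminus\cA_y^S]\le q^{-s}\,\mathbb{E}[f(1-f)]\le q^{-s}\sum_{x\in S}I(x,y).
\]
The sum of the right-hand side over $y$ is at most $8sq^{-s}/\epsilon$. Hence $\Pr[\cA_y^S]\ge\alpha^2/2$ for all but at most $R=\lceil16sq^{-s}/(\epsilon\alpha^2)\rceil$ vertices $y$.

Apply Theorem \ref{regular} with $\alpha^2/2$, $\epsilon/3$, $2C$ and $p_1$, taking the value of $s$ it provides. Since $(1+\epsilon/3)p_1\le(1+\epsilon)p$, the proof is complete.
\end{proof}

\section{Discussion}

\noindent{\bf 1.} If $d=n^{o(1)}$, then Theorem \ref{trans} holds with probability $1-o(1)$ and with $\beta$ depending only on $\alpha,\epsilon,C$. Indeed, apply it with $\epsilon/3$ and $\delta=1/2$, and let $\mu(\cdot)$ be the probability of a cycle of length at least $\beta n$. Every orbit of edges has size at least $n/2$, and $p\ge1/(2d)$. So Talagrand's inequality \cite{Ta} gives $p\mu'\ge c\,\mu(1-\mu)\log n/\log(4d)$ in the relevant range, for some constant $c>0$. A further factor $1+\epsilon/3$ in the density therefore raises $\mu$ to $1-o(1)$.

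Thus every theorem locating the giant in such a graph at $p=O(1/d)$ now yields a linear cycle as well. Examples are the hypercube and other Cartesian powers of a fixed connected transitive graph \cite{DEKK}, and the permutahedron \cite{CDE}, all at $p=(1+\epsilon)/d$. For the hypercube, Anastos \cite{An} also obtained the correct order $\beta=\Theta(\epsilon^2)$. Our constants are far worse.

\medskip

\noindent{\bf 2.} In general $\beta$ must depend on $\delta$. Take $G=K_m\,\square\,K_j$ and $p=2/m$, with $j$ fixed and $m$ large. The hypothesis of Theorem \ref{trans} holds with $\alpha$ and $C$ independent of $j$. But with probability bounded away from zero, no edge between different copies of $K_m$ is present in $G_{(1+\epsilon)p}$. In that case no cycle is longer than $n/j$.

\medskip

\noindent{\bf 3.} The sets $S$ cannot be dropped from Theorem \ref{regular}. Take a 4-regular expander on $m$ vertices and subdivide every edge once. For each new vertex $x$, take another copy of the expander, delete one of its edges, and join both ends of this edge to $x$. The resulting graph is 4-regular and has $n=\Theta(m^2)$ vertices. For constant $p$ close to $1$, its random subgraph has a giant component with high probability. Yet all its cycles have length $O(\sqrt n)$.

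This giant has no 2-connected subgraph of linear size. We conjecture that this is the only obstruction: for every host of maximum degree $d$ and $p=O(1/d)$, the threshold for a linear cycle should be the threshold for a 2-connected subgraph of linear size.

\medskip

\noindent{\bf 4.} The assumption $p=O(1/d)$ is no restriction when the degrees are bounded. By monotonicity it is also no restriction whenever the giant appears at density $O(1/d)$. Our proof does not cover transitive graphs whose threshold is of larger order, such as a very long cycle with each vertex blown up to a small clique. There Lemma \ref{trunc} fails. We expect Theorem \ref{trans} to remain true for these graphs.

\end{document}
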